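\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\vcal}{\mathcal V}
\newcommand{\jcal}{\mathcal J}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfD}{\mathsf D}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/}}{\medskip}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/}}{\medskip}

\title[Zero-sum subsequences of prescribed length]
{Zero-sum subsequences of prescribed length\\ in groups of arbitrary rank}
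\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sfs_{kn}(C_n^r)$ be the least $m$ such that among any $m$ elements of
$(\Z/n\Z)^r$ there are exactly $kn$ with sum zero. Kubertin's conjecture
predicts the value $(k+r)n-r$ when $k\ge r$. We prove an asymptotic form of
this conjecture for every modulus, uniformly in the rank: if
$k\ge(1+\delta_n)r$, then $\sfs_{kn}(C_n^r)\le (k+r)n+\delta_nrn$, where
$\delta_n=O(\log\log n/\log n)$ depends on neither $r$ nor $k$. A similar
upper bound holds in every finite abelian group. The subsequence is obtained
as a lattice point in a Newton polytope, by means of H\"ormander's
$L^2$ estimate and a variational problem for valuations on a complex torus.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The theorem of Erd\H os, Ginzburg and Ziv \cite{EGZ} says that among any
$2n-1$ integers there are $n$ whose sum is divisible by $n$. For vectors in
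$\Z^r$ the corresponding threshold grows exponentially with $r$. It is expected
to become linear in $r$ if one asks for a subsequence of length $kn$, with $k$
at least $r$. Our purpose is to prove this, with the predicted leading term,
for all moduli and all ranks simultaneously.

Let us fix the terminology. Throughout, $G$ is a finite abelian group of
exponent $n\ge2$, and $C_n=\Z/n\Z$. Terms of a sequence may be repeated.

\begin{defin}
For a positive multiple $\ell$ of $n$, the {\it generalized
Erd\H os--Ginzburg--Ziv constant\/} $\sfs_\ell(G)$ is the least $m$ such that
every sequence of $m$ elements of $G$ has a subsequence of length exactly
$\ell$ with sum zero. The {\it Davenport constant\/} $\sfD(G)$ is the least
$m$ which forces a nonempty subsequence, of any length, with sum zero.
\end{defin}

Adding $\ell-1$ zeros to a longest sequence without nonempty zero-sum
subsequences, one finds
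\begin{equation}\label{lower}
\sfs_\ell(G)\ge \ell+\sfD(G)-1,\qquad \sfs_{kn}(C_n^r)\ge (k+r)n-r .
\end{equation}
For the second inequality, take $n-1$ copies of each standard generator.
Kubertin's conjecture \cite{Ku} predicts equality in the second inequality
when $k\ge r$ (see \cite{HZ}; in \cite{BGH} it is stated for sufficiently
large $n$). Gao, Han, Peng and Sun \cite{GHPS} conjectured equality in the
first one whenever $\ell\ge\sfD(G)$. Write
$$\delta_n=C\,\frac{\log\log 3n}{\log n},$$
where $C$ is a sufficiently large absolute constant. Our main result is the
following.

\begin{maintheo}\label{main}
For all integers $n\ge2$, $r\ge1$ and $k\ge(1+\delta_n)r$,
$$(k+r)n-r\ \le\ \sfs_{kn}(C_n^r)\ \le\ (k+r)n+\delta_n\,rn .$$
\end{maintheo}

Thus the range of $k$ and the excess $\sfs_{kn}-kn$ both agree with Kubertin's
prediction up to a factor $1+\delta_n$. Nothing is assumed about the prime
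factors of $n$, and $r$ may be arbitrarily large compared with $n$. For fixed
$r$ and large $n$ the theorem covers every $k\ge r+1$. We stress that the
result is asymptotic. We do not prove the exact equalities, and the window
$r\le k<(1+\delta_n)r$ is not covered. Some error term is unavoidable in a
statement that is uniform in $r$; see \S\ref{s-examples}.

The upper bound is a special case of an estimate for arbitrary groups.

\begin{maintheo}\label{general}
Let $G$ have exponent $n\ge 2$, and put
$$B(G)=(1+\delta_n)\,n\,\frac{\log|G|}{\log n}.$$
Then $\sfs_\ell(G)\le \ell+B(G)$ for every multiple $\ell$ of $n$ with
$\ell\ge B(G)$.
\end{maintheo}

Here is an outline of the proof. A sequence $(g_i)_{i\in I}$ determines the
lattice
$$\Lambda=\Big\{\alpha\in\Z^I:\ \sum\alpha_ig_i=0,\ \ \sum\alpha_i=0\Big\}.$$
We have to find a point of the coset $\ell e_{i_0}+\Lambda$ in the open cube
$(-1,2)^I$, since such a point has coordinates $0$ and $1$. We do this by
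showing that a suitable convex body covers $\Lambda\otimes\R$ modulo
$\Lambda$. The side of the cube is $3$, and we spend it in two parts.

A little more than $2$ goes to the first part. We grade the polynomials with
exponents in a cube by the cosets of $\Lambda$, and minimize a {\it free
energy\/} $\Phi(I)$ over valuations on $(\C^*)^I$. The minimizer singles out a
rational subspace $E$, and a Newton polytope which covers $E$ modulo
$\Lambda$ (Proposition~\ref{structure}). A little less than $1$ goes to the
quotient by $E$, which we cover with a zonotope generated by the vectors
$n(e_i-e_j)$. This costs $n$ chosen terms and $n$ omitted terms for each
dimension. The key estimate, Proposition~\ref{growth}, shows that each such
dimension accounts for almost $\log n$ of free energy. Since the total free
energy is at most about $\log|G|$, we arrive at the quantity $B(G)$.

We close with earlier work. Gao \cite{Ga1,Ga2} proved equality in the first
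inequality of (\ref{lower}) for $\ell\ge|G|$, which for $C_n^r$ means
$k\ge n^{r-1}$. For $p$-groups, algebraic methods give much smaller
thresholds; see \cite{Ku,GHPS,He}. For general moduli, Han and Zhang \cite{HZ}
obtained the asymptotic formula with error $O(n/\log n)$ for $r=3$, $k\ge6$
and for $r=4$, $k\ge18$. In higher fixed rank they treated certain values of
$k$, with a constant depending on $r$. Zhang and Zhang \cite{ZZ} recently
completed the case $r=3$, $k\ge3$. These error terms are smaller than ours by
a factor $\log\log n$, but they concern bounded rank. For the Davenport
constant, where the length is not prescribed, a bound linear in both rank and
exponent was recently proved by Wang \cite{Wa}.

The closest method is that of Luo \cite{Lu}, in integer programming. He
minimizes a weighted count of polynomials, and rounds along the subspace
determined by the minimizer by means of H\"ormander's theorem. Our
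Lemma~\ref{cover} and Proposition~\ref{structure} follow the same pattern. We
prove them in the form we need, because the constant $2$ is essential. Our
functional is a finite-dimensional analogue of the $H$-invariant of
K-stability \cite{HL,BLXZ}, and bases adapted to two filtrations are a
standard device of that subject \cite{AZ}.

\section{Background on valuations and Laurent polynomials}

\subsection{Valuations on a torus}
A lattice $X$ determines the torus $T=\operatorname{Spec}\C[X]$, with identity
$e$ and invariant volume form $\Omega=\bigwedge dz_i/z_i$. We write $\Newt(f)$
for the Newton polytope of $f\in\C[X]$.

Let $\vcal(T)$ be the set of quasi-monomial valuations of $\C(T)$, the trivial
one included, which have a center on $T$ containing $e$. For $v\in\vcal(T)$
we have $v\ge0$ on $\C[X]$, and $v(f)=0$ if $f(e)\ne0$. The log discrepancy is
denoted by $A(v)$. For a {\it divisorial\/} valuation
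$v=b\operatorname{ord}_P$, where $b>0$ and $P$ is a prime divisor on a smooth
model, $A(v)=b(1+\operatorname{ord}_P\Omega)$.

A divisor $\sum c_j\dv f_j$ with $c_j\ge0$ is {\it lc at $e$\/} if
$\sum c_jv(f_j)\le A(v)$ for all $v\in\vcal(T)$. It is {\it klt at $e$\/} if
the inequality is strict for nontrivial $v$; equivalently,
$\prod|f_j|^{-2c_j}$ is integrable near $e$. We use the following standard
facts. General references are \cite{La,JM}.

\begin{enumerate}
\item[(V1)] Given finitely many nonzero $f_j$, a log resolution provides a
finite complex of simplicial cones in $\vcal(T)$, one cone for each stratum
whose image contains $e$. On each cone $A(v)$ and the $v(f_j)$ are linear.
Nonzero rational points are divisorial, and the center is constant on each
relatively open cone. Every $v\in\vcal(T)$ has a {\it retraction\/} $v'$ in
the complex with $v'(f_j)=v(f_j)$ for all $j$ and $A(v')\le A(v)$ \cite{JM}.
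\item[(V2)] On a smooth variety, multiplier ideals satisfy
$$\jcal\big((\mathfrak a_1+\dots+\mathfrak a_D)^c\big)=
\sum_{c_j\ge0,\ \sum c_j=c}\jcal(\mathfrak a_1^{c_1}\cdots\mathfrak a_D^{c_D})$$
\cite{Ta,JoM}.
\item[(V3)] The log canonical threshold at $e$ is lower semicontinuous on the
nonzero polynomials of bounded degree \cite{DK}.
\item[(V4)] The restriction of a divisorial valuation to a subfield containing
$\C$ is divisorial or trivial \cite[Lemma~4.1]{BHJ}.
\end{enumerate}

\subsection{Restriction and differentiation}

\begin{lem}\label{restrict}
Let $X_0\subset X$ be a sublattice, with torus $T_0$. Let $v\in\vcal(T)$ be
divisorial or trivial, and let $v_0\in\vcal(T_0)$ be its restriction. Then
$w:=A(v)-A(v_0)\ge0$. If $X=X_0\oplus\Z$, and $z$ is the coordinate of the
last summand, then $v(z\partial_zf)\ge v(f)-w$ for all $f\in\C[X]$.
\end{lem}

\begin{proof}
A wedge product of logarithmic differentials has at most a simple pole along
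any prime divisor. Hence, if such a product equals $g\Omega$, then
$v(g)+A(v)\ge0$.

Suppose $v_0$ is a multiple of $\operatorname{ord}_{P}$. Choose rational
functions $t_1,t_2,\dots$ on $T_0$ which are local coordinates at a general
point of $P$, with $P=\{t_1=0\}$. The form
$\omega=\bigwedge dt_j/t_j=h\,\Omega_{T_0}$ has a simple pole along $P$, so
$v(h)=-A(v_0)$. If $v_0$ is trivial, take $\omega=\Omega_{T_0}$ and $h=1$.

Wedging $\omega$ with logarithmic differentials of suitable monomials gives a
nonzero constant times $h\Omega$. Thus $w\ge0$. For the last assertion, use
$\omega\wedge df/f=\pm h\,(z\partial_zf/f)\,\Omega$.
\end{proof}

\section{Newton polytopes and lattice coverings}

\begin{lem}\label{cover}
Suppose that $\sum c_j\dv f_j$ is lc at $e$, and that $\sum c_jv(f_j)=A(v)$
for a divisorial valuation $v$ with center $\{e\}$. Then
$K=\sum c_j\Newt(f_j)$ satisfies $K+X=X\otimes\R$.
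\end{lem}

\begin{proof}
Let $X=\Z^d$ and $a\in\R^d$. We show that $K+a$ contains a lattice point.
Given $0<\delta<1$, choose $0<\ep<\delta$ with
$\ep A(v)<\delta\min_iv(z_i-1)$, and put
$$\varphi=(1-\ep)\sum c_j\log|f_j|+\frac\delta2\log\sum|z_i-1|^2
+\frac\delta2\log(1+|z|^2)+\sum a_i\log|z_i| .$$
This function is plurisubharmonic on $T$, and $i\partial\bar\partial\varphi$
dominates a K\"ahler form. The divisor $(1-\ep)\sum c_j\dv f_j$ is klt at
$e$, so $e^{-2\varphi}$ is locally integrable on $U\sm\{e\}$ for some
neighborhood $U$ of $e$. It is not integrable at $e$, because
$(1-\ep)A(v)+\delta\min_i v(z_i-1)>A(v)$.

Let $\chi\in C_c^\infty(U)$ equal $1$ near $e$. H\"ormander's theorem on the
Stein manifold $T$ (\cite{Ho}, \cite[Ch.~VIII, \S6]{De}) gives $g$ with
$\bar\partial g=\bar\partial\chi$ and $\int|g|^2e^{-2\varphi}|\Omega|^2<\infty$.
Near $e$ the function $g$ is holomorphic, and it must vanish at $e$. Therefore
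$f=\chi-g=\sum f_\alpha z^\alpha$ is holomorphic on $T$, with $f(e)=1$.

Let $h$ be the support function of $K'=(1-\ep)K+a+2\delta\Sigma$, where
$\Sigma$ is the standard simplex. Then
$\varphi\le h(\log|z_1|,\dots,\log|z_d|)+O(1)$. Since $\chi$ has compact
support, Parseval's identity gives
$$\sum_\alpha|f_\alpha|^2\int_{\R^d}e^{2\langle\alpha,x\rangle-2h(x)}\,dx<\infty .$$
The integral diverges if $\alpha\notin K'$. So $K'$ contains a lattice point.
Letting $\delta\to0$, and using the discreteness of $X$, we find one in $K+a$.
\end{proof}

\begin{cor}\label{zonotope}
Let $X$ have rank $d$, and let $(a_1,\dots,a_d)$ be a random tuple of linearly
independent vectors of $X$, taking finitely many values. Then the Minkowski
average $K=\E\sum_i[-a_i/2,a_i/2]$ satisfies $K+X=X\otimes\R$.
\end{cor}

\begin{proof}
We may assume $d\ge1$. For each tuple, the functions $z^{a_i}-1$ are local
coordinates at $e$. Hence $\sum_iv(z^{a_i}-1)\le A(v)$ on $\vcal(T)$, with
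equality for $v=\operatorname{ord}_e$. Take expectations and apply
Lemma~\ref{cover}.
\end{proof}

\section{The free energy of a grading}

\subsection{Definition}
Fix an integer $q\ge10$, and set
$$N=2q+2,\qquad \rho=\min_{w\ge0}\ e^w\sum_{t=0}^{N-1}e^{-tw/q},\qquad
\beta=\frac1{16q^2N}.$$
For a finite set $I$, let $T_I=(\C^*)^I$, and let $V_I$ be the span of the
monomials $z^\alpha$ with $\alpha\in\{0,\dots,N-1\}^I$. A {\it grading\/} is a
homomorphism $\gamma$ from $\Z^I$ to an abelian group. It splits $V_I$ into the
subspaces $V_{I,\chi}$ spanned by the monomials with $\gamma(\alpha)=\chi$.
Subsets of $I$ are given the restricted grading.

For $v\in\vcal(T_I)$ and a subspace $U\subset V_I$, put
\begin{equation}\label{Zdef}
Z_v(U)=\frac1q\int_{\R}\codim_U\{f\in U:v(f)\ge\lambda\}\;e^{-\lambda/q}\,d\lambda .
\end{equation}
This quantity increases with $U$. Every basis $(f_j)$ of $U$ satisfies
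\begin{equation}\label{basis}
\sum_je^{-v(f_j)/q}\ge Z_v(U).
\end{equation}
Equality holds exactly when the basis is {\it adapted\/} to $v$, which means
that each subspace $\{v\ge\lambda\}$ is spanned by basis vectors.

\begin{defin}
Let $\psi_{I,v}(\chi)=\rho^{-|I|}e^{A(v)}Z_v(V_{I,\chi})$. The {\it free
energy\/} of the grading is
$$\Phi_\gamma(I)=\inf_{v\in\vcal(T_I)}\ \log\sum_\chi\psi_{I,v}(\chi).$$
In particular $\Phi_\gamma(\emptyset)=0$.
\end{defin}

The infimum may be restricted to divisorial and trivial valuations: choose an
adapted basis, retract by (V1), approximate by rational points, and use
(\ref{basis}). It also follows from (\ref{basis}) that refining a grading
cannot decrease its free energy. Finally,
\begin{equation}\label{upper}
\Phi_\gamma(I)\le\log\#\{\chi:V_{I,\chi}\ne0\}.
\end{equation}
To see this, take $v=w\operatorname{ord}_e$, where $w$ attains the minimum
defining $\rho$. The basis $\prod(z_i-1)^{\alpha_i}$ shows that
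$e^{A(v)}Z_v(V_I)=\rho^{|I|}$. Hence $\psi_{I,v}\le1$.

\subsection{The subspace determined by a minimizer}
The goal of this section is the following result.

\begin{prop}\label{structure}
Let $\Lambda=\ker\gamma$. There is a subspace $E\subset\R^I$, spanned by
$\Lambda\cap E$, with the following properties.
\begin{enumerate}
\item[i)] If $\pi:\R^I\to\R^I/E$ is the projection, then the refined grading
$(\gamma,\pi)$ satisfies $\Phi_{(\gamma,\pi)}(I)=\Phi_\gamma(I)$.
\item[ii)] Every point of $E$ is congruent modulo $\Lambda\cap E$ to a point
$y$ with $\|y\|_\infty\le1+\frac1{2q}$.
\end{enumerate}
\end{prop}

We first show that the infimum is attained. Call a basis $\mathcal B=(f_j)$ of
$V_I$ {\it homogeneous\/} if it is a union of bases of the $V_{I,\chi}$. Put
$$F_{\mathcal B}(v)=A(v)+\log\sum_je^{-v(f_j)/q}.$$
Since $1\in V_I$, some $f_{j_0}$ does not vanish at $e$. Thus
$F_{\mathcal B}\ge A$, and $F_{\mathcal B}$ attains its minimum by (V1).

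Let $\Pi_{\mathcal B}$ be the set of probability vectors $p$ such that
$q^{-1}\sum p_j\dv f_j$ is lc at $e$. It is a polytope, and it contains all
probability vectors close to the one concentrated at $j_0$. Write
$H(p)=-\sum p_j\log p_j$ and $h(\mathcal B)=\max_{\Pi_{\mathcal B}}H$. Gibbs'
inequality gives $H(p)\le F_{\mathcal B}(v)$ for $p\in\Pi_{\mathcal B}$, and
equality forces
\begin{equation}\label{gibbs}
p_j=\frac{e^{-v(f_j)/q}}{\sum_ie^{-v(f_i)/q}},\qquad
\frac1q\sum_jp_jv(f_j)=A(v).
\end{equation}

\begin{lem}\label{minimax}
$h(\mathcal B)=\min_vF_{\mathcal B}(v)$.
\end{lem}

\begin{proof}
Let $p$ maximize $H$ on $\Pi_{\mathcal B}$. All its entries are positive,
because $\Pi_{\mathcal B}$ contains a positive vector and $-x\log x$ has
infinite slope at $0$. With $\lambda_j=-\log p_j$, the first-order condition
reads
\begin{equation}\label{first}
\sum_jp_j'\lambda_j\le H(p)\qquad(p'\in\Pi_{\mathcal B}).
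\end{equation}
Suppose that $H(p)<\min F_{\mathcal B}$. Choose rational numbers $\mu_j$ with
$H(p)<\mu_j+\lambda_j<\min F_{\mathcal B}$. Then
\begin{equation}\label{strict}
\min_j\big(v(f_j)/q+\mu_j\big)<A(v)\qquad\text{for every }v\in\vcal(T_I),
\end{equation}
since otherwise $F_{\mathcal B}(v)\le\log\sum e^{\mu_j}<\min F_{\mathcal B}$.

Take a rational $\tau>0$ so large that all $a_j=q(1+\mu_j/\tau)$ are positive,
and a positive integer $\nu$ such that all $\nu a_j$ are integers. On
$T_I\times\C$, with last coordinate $t$, let $\mathfrak a$ be the ideal
generated by the $f_j^\nu t^{\nu a_j}$. We claim that
$\jcal(\mathfrak a^{1/(q\nu)})$ is trivial at $(e,0)$. Retracting to the
product of a log resolution of $\prod f_j$ with $\C$, we need only check that
$$\frac1q\min_j\big(v(f_j)+a_j\tau'\big)<A(v)+\tau'$$
for $v\in\vcal(T_I)$ and $\tau'\ge0$, not both trivial. For $\tau'=\tau$ this
is (\ref{strict}), and the case $\tau'>0$ follows by scaling. For $\tau'=0$,
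use $j=j_0$.

By (V2), there is a probability vector $p'$ such that
$\prod(|f_j||t|^{a_j})^{-2p'_j/q}$ is integrable near $(e,0)$. By Fubini's
theorem, $p'\in\Pi_{\mathcal B}$ and $\sum p'_ja_j<q$. The last inequality
means $\sum p_j'\mu_j<0$. Hence $\sum p'_j\lambda_j>H(p)$, contrary to
(\ref{first}).
\end{proof}

Call $v$ {\it optimal\/} if it attains the infimum defining $\Phi_\gamma(I)$.

\begin{lem}\label{unique}
Optimal valuations exist, and any two of them agree on each $V_{I,\chi}$.
\end{lem}

\begin{proof}
Put $F_*=\Phi_\gamma(I)+|I|\log\rho$. By (\ref{basis}) and
Lemma~\ref{minimax}, $F_*$ is the infimum of $h$ over homogeneous bases.
Declare the monomials orthonormal. Every filtration has an adapted orthonormal
basis, so we may restrict to the compact set of orthonormal homogeneous bases.

The function $h$ is lower semicontinuous. Indeed, by moving
$p\in\Pi_{\mathcal B}$ towards the vertex $j_0$, we can approximate it by
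rational probability vectors $p'$ whose divisors are klt at $e$. Apply (V3) to
$\prod f_j^{\nu p'_j}$, where $\nu$ clears denominators. It follows that
$p'\in\Pi_{\mathcal B'}$ for all $\mathcal B'$ near $\mathcal B$. So
$h(\mathcal B)=F_*$ for some $\mathcal B$, and a minimizer of $F_{\mathcal B}$
is optimal.

Now let $v,v'$ be optimal. Two filtrations of a vector space have a common
adapted basis, so there is a homogeneous $\mathcal B$ adapted to both
valuations on each $V_{I,\chi}$. Then
$F_*\le h(\mathcal B)\le F_{\mathcal B}(v)=F_{\mathcal B}(v')=F_*$. By
(\ref{gibbs}), the difference $v(f_j)-v'(f_j)$ is independent of $j$. It
vanishes for $j=j_0$, and the assertion follows.
\end{proof}

\subsection{Proof of Proposition \ref{structure}}
By Lemma~\ref{unique}, the optimal valuations induce a single filtration on
each $V_{I,\chi}$. The torus $T_I$ acts on these spaces by translation. Let
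$T'$ be the identity component of the algebraic subgroup which preserves all
the filtrations. Let $E$ be the span of the characters that are trivial on
$T'$. The annihilator of $\Lambda$ acts by scalars on each $V_{I,\chi}$, so
$E\subset\Lambda\otimes\R$. As $E$ is rational, $X_0:=\Lambda\cap E$ spans $E$.

We claim that the center $W$ of any optimal $v$ lies in $T'$. For $t\in W$,
the translated valuation $f\mapsto v(f(t^{-1}\,\cdot))$ has center
$t^{-1}W\ni e$ and the same log discrepancy. It is therefore optimal. By
Lemma~\ref{unique}, $t$ preserves the filtrations. Since $W$ is irreducible
and contains $e$, the claim follows.

The eigenspaces of $T'$ in $V_{I,\chi}$ are the pieces $V_{I,\chi,\xi}$ of the
refined grading, where $\xi\in\R^I/E$. The filtrations are $T'$-stable. Hence
there is a basis $\mathcal B=(f_j)$ which is homogeneous for $(\gamma,\pi)$
and adapted to $v$ on each $V_{I,\chi}$. This proves i).

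To prove ii), we may assume $E\ne0$, so that $T'\ne T_I$. Replace $v$ by its
retraction for $\mathcal B$, which is again optimal. Since
$h(\mathcal B)=F_{\mathcal B}(v)=F_*$, there is $p\in\Pi_{\mathcal B}$
satisfying (\ref{gibbs}). Consider the function $A-q^{-1}\sum p_j(\cdot)(f_j)$
on the relatively open cone containing $v$. It is linear and nonnegative, and
it vanishes at $v$, so it vanishes identically. In particular it vanishes at a
divisorial valuation $v_1$ with center in $T'$.

Write $f_j=z^{\alpha_j}g_j$ with $g_j\in\C[X_0]$, and let $T_0$ be the torus
of $X_0$. The map $T_I\to T_0$ is a submersion, so $q^{-1}\sum p_j\dv g_j$ is
lc at the identity of $T_0$. Let $v_0$ be the restriction of $v_1$. For
$\alpha\in X_0$ the function $z^\alpha-1$ vanishes on $T'$. Thus $v_0$ is
divisorial, with center the identity. By Lemma~\ref{restrict},
$$A(v_0)\le A(v_1)=q^{-1}\sum p_jv_0(g_j)\le A(v_0).$$
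Lemma~\ref{cover} now shows that $K_0=q^{-1}\sum p_j\Newt(g_j)$ satisfies
$K_0+X_0=E$. Moreover,
\begin{equation}\label{incube}
K_0+q^{-1}\sum p_j\alpha_j\ \subset\ [0,2+1/q]^I .
\end{equation}

It remains to center this polytope. Let $\mathbf 1=(1,\dots,1)$. The map
$f\mapsto z^{(N-1)\mathbf 1}f(z^{-1})$ permutes the spaces $V_{I,\chi}$, so
the valuation $f\mapsto v(f(z^{-1}))$ is optimal. By Lemma~\ref{unique},
$Z_v$ takes equal values on any two refined pieces that are exchanged by
$\alpha\mapsto(N-1)\mathbf 1-\alpha$. The total weight which $p$ gives to a
refined piece is proportional to its $Z_v$. Consequently
$$q^{-1}\sum p_j\alpha_j\equiv\Big(1+\frac1{2q}\Big)\mathbf 1\pmod E .$$
Subtracting the right side from (\ref{incube}), we obtain a translate of $K_0$
inside $E$ on which $\|y\|_\infty\le1+\frac1{2q}$. \qed

\section{Growth of the free energy}

For $\kappa>0$, let $\Delta(\kappa)$ be the positive solution of
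\begin{equation}\label{Delta}
\Delta\,e^{(1+4/q)\Delta}=\kappa\,q^{-14}.
\end{equation}
Then $\Delta(\kappa)$ is strictly increasing, and $\Delta(\kappa)/\kappa$ is
strictly decreasing. This section is devoted to the following estimate.

\begin{prop}\label{growth}
Let $I\neq\emptyset$, and let $\pi:\R^I\to W$ be a linear surjection with
$w_i:=\pi(e_i)\ne0$ for all $i$. Put $\Phi'=\Phi_{(\gamma,\pi)}$ and
$$\kappa=\min_{F\subsetneq W}\frac{\#\{i:w_i\notin F\}}{\codim F},$$
the minimum being over linear subspaces. Then:
\begin{enumerate}
\item[i)] there is a nonempty $S\subset I$ with
$\Phi'(I)-\Phi'(I\sm S)\ge|S|\,\Delta(\kappa)/\kappa$;
\item[ii)] $\Phi'(I)\ge\Delta(\kappa)\dim W$.
\end{enumerate}
\end{prop}

\subsection{Adding one variable}
The next lemma holds for an arbitrary grading.

\begin{lem}\label{step}
Let $i\in J$ and $J'=J\sm\{i\}$. Let $v\in\vcal(T_J)$ be divisorial or
trivial, with restriction $v'$ to $T_{J'}$. Then
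$$\psi_{J,v}(\chi)\ge\frac{1-\beta}N\sum_{j=0}^{N-1}
\psi_{J',v'}\big(\chi-j\gamma(e_i)\big)
+\beta\max_{0\le j<N}\psi_{J',v'}\big(\chi-j\gamma(e_i)\big).$$
\end{lem}

\begin{proof}
We have $V_{J,\chi}=\bigoplus_jz_i^jU_j$, where
$U_j=V_{J',\chi-j\gamma(e_i)}$. List the indices as $j_0,\dots,j_{N-1}$ so
that $Z_{v'}(U_{j_t})$ is nonincreasing in $t$. Put $w=A(v)-A(v')$.

If $f=\sum_{a\le t}z_i^{j_a}u_a$ with $u_a\in U_{j_a}$, then
$\prod_{a<t}(z_i\partial_i-j_a)f$ is a nonzero constant times
$z_i^{j_t}u_t$. By Lemma~\ref{restrict}, $v'(u_t)\ge v(f)-tw$. Filtering
$V_{J,\chi}$ by $t$, we obtain
$$\dim\{f\in V_{J,\chi}:v(f)\ge\lambda\}\le
\sum_t\dim\{u\in U_{j_t}:v'(u)\ge\lambda-tw\}.$$
Inserting this in (\ref{Zdef}) gives
\begin{equation}\label{sorted}
\psi_{J,v}(\chi)\ge\sum_ta_t\,\psi_{J',v'}\big(\chi-j_t\gamma(e_i)\big),
\qquad a_t=\rho^{-1}e^{w-tw/q}.
\end{equation}
The $a_t$ are nonincreasing, $\sum a_t\ge1$, and $a_0\ge1/\rho$.

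For $t$ uniform in $\{0,\dots,N-1\}$, the variable $1-t/q$ has mean $-1/(2q)$
and second moment at most $1$. Test the minimum defining $\rho$ at $1/(4q)$,
and use $e^x\le1+x+x^2$ for $|x|\le1$. This gives $\rho\le N(1-N\beta)$, and
so $a_0\ge1/N+\beta$. The partial sums of the $a_t$ are concave, whence
$$\sum_{t<b}a_t\ge\beta+(1-\beta)b/N\qquad(1\le b\le N).$$
The lemma follows from (\ref{sorted}) by summation by parts.
\end{proof}

\subsection{A controlled random walk}
The inequality of Lemma~\ref{step} describes a walk whose steps are uniformly
random, except that with probability $\beta$ we may choose the step. The next
lemma measures the gain from this small amount of control.

\begin{lem}\label{walk}
Let $u_1,\dots,u_m\in\R^s$ be unit vectors with
$\sum u_tu_t^T=\kappa\,\mathrm{Id}$, and let $w_t=\sigma_tu_t$, where
$0<\sigma_1\le\dots\le\sigma_m$. Suppose that the finitely supported functions
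$\Psi_0,\dots,\Psi_m\ge0$ on $\R^s$ satisfy
$$\Psi_t(y)\ge\frac{1-\beta}N\sum_{j=0}^{N-1}\Psi_{t-1}(y-jw_t)
+\beta\max_{0\le j<N}\Psi_{t-1}(y-jw_t).$$
Then $\sum_y\Psi_m(y)\ge\Psi_0(0)\,e^{s\Delta(\kappa)}$.
\end{lem}

\begin{proof}
Put $c=(N-1)/2$. After translating $\Psi_t$ by $c(w_1+\dots+w_t)$, we may let
$j$ range over $\{-c,-c+1,\dots,c\}$. Set
$$\eta=1/q,\qquad\zeta=\beta c\eta,\qquad\zeta_1=(1+\eta)\zeta,\qquad
R=c^2/(\eta\zeta).$$
Note that $R/\zeta=\beta^{-2}\eta^{-3}\le2304\,q^9\le q^{13}$.

We construct a Markov chain $Y_t=Y_{t-1}+X_tw_t$ with $Y_0=0$, together with
deterministic matrices $R^2\,\mathrm{Id}=Q_0\le Q_1\le\cdots$ such that
\begin{equation}\label{cov}
\E\,Y_tY_t^T\le\sigma_t^2Q_t\qquad(t\ge1).
\end{equation}
At step $t$, abbreviate $Y=Y_{t-1}$, $Q=Q_{t-1}$, $u=u_t$ and
$\sigma=\sigma_t$. Since the $\sigma_t$ increase, $\E\,YY^T\le\sigma^2Q$. Put
$$x_t=(u^TQ^{-1}u)^{1/2}\le\frac1R,\qquad b=\frac{\eta\,Q^{-1}u}{\sigma x_t},
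\qquad\phi=c\langle b,w_t\rangle=c\eta x_t .$$
Then $\E\langle b,Y\rangle^2\le\eta^2$, $\ 0<\phi\le\eta^3$, and
$\beta\phi=\zeta x_t$.

Give the step from $y$ to $y+jw_t$ the weight $(1-\beta)/N$, and for $j=\pm c$
add the weight
$$\frac\beta2\big(1\pm\sin\langle b,y\pm cw_t\rangle\big).$$
Call the result $k_t(y,j)$. The two additional weights arriving at any given
point are nonnegative and sum to $\beta$. So the hypothesis implies
\begin{equation}\label{kernel}
\Psi_t(y')\ge\sum_j\Psi_{t-1}(y'-jw_t)\,k_t(y'-jw_t,j).
\end{equation}
The weights leaving $y$ satisfy
$$\mu_t(y):=\sum_jk_t(y,j)=1+\beta\sin\phi\,\cos\langle b,y\rangle,\qquad
\sum_jj\,k_t(y,j)=\beta c\cos\phi\,\sin\langle b,y\rangle .$$
Given $Y=y$, let $X_t=j$ with probability $k_t(y,j)/\mu_t(y)$.

\smallskip\noindent{\it The gain in mass.}
We have $\E\cos\langle b,Y\rangle\ge1-\eta^2/2$, and $\log(1+x)\ge x-x^2$ for
$|x|\le1/2$. Therefore
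\begin{equation}\label{gain}
\E\log\mu_t(Y)\ge\beta\sin\phi\,(1-\eta^2/2)-\beta^2\phi^2\ge(1-\eta)\zeta x_t .
\end{equation}

\smallskip\noindent{\it The growth of the covariance.}
We have $|\E(X_t|Y)|\le(1+\eta)\beta c\,|\langle b,Y\rangle|$, so this
conditional mean has $L^2$ norm at most $\zeta_1$. Let $\xi=\E(X_tY)/\sigma$.
By the Cauchy--Schwarz inequality,
$\langle a,\xi\rangle^2\le\zeta_1^2\,a^TQa$ for all $a$; that is,
$\xi^TQ^{-1}\xi\le\zeta_1^2$. Now
$$\sigma^{-2}\E\,Y_tY_t^T\le Q+u\xi^T+\xi u^T+c^2uu^T\le
Q+\Big(\frac{\zeta_1}{x_t}+c^2\Big)uu^T+\frac{x_t}{\zeta_1}\xi\xi^T .$$
Define $Q_t$ to be the last matrix. Then (\ref{cov}) holds. Since
$c^2x_t\le\eta\zeta$,
\begin{equation}\label{det}
\log\frac{\det Q_t}{\det Q}\le\tr\big(Q^{-1}(Q_t-Q)\big)
\le2\zeta_1x_t+c^2x_t^2\le2(1+2\eta)\zeta x_t .
\end{equation}

\smallskip\noindent{\it Conclusion.}
Let $D=\zeta\sum_tx_t/s$. As $Q_{t-1}\le Q_m$, we have
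$x_t\ge|Q_m^{-1/2}u_t|\ge u_t^TQ_m^{-1/2}u_t$. Sum over $t$, and use the
inequality of arithmetic and geometric means together with (\ref{det}):
$$\sum_tx_t\ge\kappa\tr Q_m^{-1/2}\ge\kappa s\,(\det Q_m)^{-1/(2s)}
\ge\kappa sR^{-1}e^{-(1+2\eta)D}.$$
Thus $De^{(1+2\eta)D}\ge\kappa q^{-13}$. Since
$(1+4\eta)(1-\eta)\ge1+2\eta$, comparison with (\ref{Delta}) gives
$(1-\eta)D\ge\Delta(\kappa)$. Finally, by (\ref{kernel}), Jensen's inequality
and (\ref{gain}),
$$\sum_y\Psi_m(y)\ge\Psi_0(0)\,\E\prod_t\mu_t(Y_{t-1})
\ge\Psi_0(0)\,e^{(1-\eta)sD}\ge\Psi_0(0)\,e^{s\Delta(\kappa)} .$$
\end{proof}

\subsection{Proof of Proposition \ref{growth}}
We use the theorem on radial isotropic position (\cite{KT}; see also
\cite{Ba,Fo}). It concerns $m$ nonzero vectors $w_i\in\R^s$ such that every
subspace $F'\ne0,\R^s$ contains fewer than $m\dim F'/s$ of them. It asserts
that, after an invertible linear change of coordinates,
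$\sum w_iw_i^T/|w_i|^2=(m/s)\,\mathrm{Id}$.

Choose $F$ attaining the minimum $\kappa$, of the largest possible dimension.
Put $S=\{i:w_i\notin F\}$ and $s=\codim F$, so that $|S|=\kappa s$. By the
choice of $F$, the images in $W/F$ of the $w_i$ with $i\in S$ satisfy the
hypothesis just stated. Put them in radial isotropic position, and list them in
order of increasing length. Let $J_t$ consist of $I\sm S$ and the first $t$
elements of $S$.

Let $v\in\vcal(T_I)$ be divisorial or trivial, and let $v_t$ be its
restriction to $T_{J_t}$. For the grading $(\gamma,\pi)$, let $\Psi_t(y)$ be
the sum of $\psi_{J_t,v_t}$ over the degrees whose $W$-component maps to
$y\in W/F$. Summing Lemma~\ref{step} over these degrees gives the hypothesis
of Lemma~\ref{walk}, since a sum of maxima is at least the maximum of the
sums. The function $\Psi_0$ is supported at $0$, and
$\Psi_0(0)\ge e^{\Phi'(I\sm S)}$. Applying Lemma~\ref{walk} and taking the
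infimum over $v$, we get
\begin{equation}\label{drop}
\Phi'(I)\ge\Phi'(I\sm S)+s\Delta(\kappa).
\end{equation}
This is i).

We prove ii) by induction on $\dim W$. If $F=0$, then $S=I$ and (\ref{drop})
suffices. Otherwise, the minimality of $\kappa$ shows that each
$F'\subsetneq F$ omits at least $\kappa\dim(F/F')$ of the vectors $w_i$ with
$i\notin S$. So these vectors span $F$, and their own minimal ratio is at
least $\kappa$. By induction $\Phi'(I\sm S)\ge\Delta(\kappa)\dim F$, and ii)
follows from (\ref{drop}). \qed

\section{Zero sums of prescribed length}

\subsection{An explicit criterion}
Put
$$\theta=1-\frac2q,\qquad\kappa_0=\frac n\theta,\qquad
\Delta_0=\Delta(\kappa_0),\qquad\ep=\frac{\Delta_0}{\kappa_0}.$$

\begin{prop}\label{criterion}
Let $g_1,\dots,g_m\in G$, and let $\ell$ be a positive multiple of $n$.
Suppose that
$$\min(\ell,m-\ell)\ge B_1+\frac{2m}q,\qquad\text{where}\quad
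B_1=\kappa_0\Big(\frac{\log(mN|G|)}{\Delta_0}-1\Big).$$
Then some $\ell$ of the terms have sum zero.
\end{prop}

\begin{proof}
Use the grading $\gamma(\alpha)=(\sum\alpha_ig_i,\sum\alpha_i)\in G\times\Z$,
and write $\Phi=\Phi_\gamma$.

\smallskip\noindent{\it Step 1: discarding terms.}
Choose $I\subset\{1,\dots,m\}$ maximizing $\ep|I|-\Phi(I)$. By (\ref{upper}),
the full index set has free energy at most $\log(mN|G|)=\ep(B_1+\kappa_0)$.
Comparing $I$ with the full set and with its own subsets, we find
\begin{gather}
(m-|I|)+\Phi(I)/\ep\le B_1+\kappa_0,\label{large}\\
\Phi(I)-\Phi(I\sm S)\le\ep|S|\qquad(S\subset I).\label{stable}
\end{gather}
We have $B_1>0$, because $\Delta_0e^{\Delta_0}<n\le|G|$. The hypothesis gives
$\theta m\ge n+B_1$, hence $m>\kappa_0+B_1$. So $I\ne\emptyset$ by
(\ref{large}).

Apply Proposition~\ref{structure} to $I$, obtaining $\Lambda$, $E$ and
$\pi:\R^I\to W=\R^I/E$. The sum of the coordinates vanishes on $E$. It
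therefore descends to a linear form on $W$, equal to $1$ on each
$w_i=\pi(e_i)$. Let $W_0$ be its kernel, and $d=\dim W_0$. Then $\pi(\Lambda)$
is a lattice of full rank in $W_0$, and it contains every $n(w_i-w_j)$.

Let $\kappa$ and $\Phi'$ be as in Proposition~\ref{growth}. We know that
$\Phi'(I)=\Phi(I)$ and $\Phi'(I\sm S)\ge\Phi(I\sm S)$. So part i) of that
proposition and (\ref{stable}) give $\Delta(\kappa)/\kappa\le\ep$, which means
that $\kappa\ge\kappa_0$. Part ii) then gives
$\Phi(I)\ge(d+1)\Delta_0$. By (\ref{large}),
$$(m-|I|)+nd\le B_1 .$$
Together with the hypothesis, this yields
\begin{equation}\label{room}
\min(\ell,|I|-\ell)\ge nd+2|I|/q .
\end{equation}
As $n$ divides $\ell$, we even have $\ell\ge n(d+1)$. Consequently
\begin{equation}\label{capacity}
\theta|I|\ge n(2d+1).
\end{equation}

\smallskip\noindent{\it Step 2: covering the quotient.}
We recall Edmonds' description of the spanning set polytope of a matroid
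(\cite{Ed}, \cite[Ch.~40]{Sc}). A vector $x\in[0,1]^I$ dominates a convex
combination of bases if the sum of its entries outside each flat is at least
the corank of that flat. Since $\kappa\ge\kappa_0$, this applies to the
constant vector $1/\kappa_0$. We obtain a random set $P\subset I$, indexing a
basis of $W$, such that $b_i:=\operatorname{Prob}(i\in P)\le\theta/n$.

The numbers $\theta-nb_i$ are nonnegative, and by (\ref{capacity}) their sum is
at least $nd$. So there is a probability vector $\nu$ on $I$ with
$n(b_i+d\nu_i)\le\theta$ for all $i$. Choose $j\in I$ with law $\nu$,
independently of $P$. The vectors $w_i-w_j$, $i\in P$, span $W_0$. Select $d$
pairs $(i,j)$ for which they are linearly independent, and form the zonotope
$$K=\E\sum_{(i,j)\ \rm selected}\Big[-\frac n2,\frac n2\Big](e_i-e_j)
\ \subset\ \R^I .$$
By Corollary~\ref{zonotope}, $\pi(K)+\pi(\Lambda)=W_0$. Let $t_i$ be $n$ times
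the expected number of selected pairs that contain $i$. Then
$$t_i\le n(b_i+d\nu_i)\le\theta,\qquad\sum_it_i=2nd,\qquad
|z_i|\le t_i/2\quad(z\in K).$$

\smallskip\noindent{\it Step 3: rounding.}
By (\ref{room}), there is $x^0\in\R^I$ with
$$\sum_ix_i^0=\ell,\qquad
\frac1q+\frac{t_i}2\le x_i^0\le1-\frac1q-\frac{t_i}2 .$$
Fix $i_0\in I$, and let $a=\ell e_{i_0}$. Then $\gamma(a)=(0,\ell)$ and
$\pi(a-x^0)\in W_0$. By Step 2, there is $z\in K$ with
$a-x^0-z\in E+\Lambda$. By Proposition~\ref{structure}\,ii), there is $y$ with
$\|y\|_\infty\le1+\frac1{2q}$ such that
$$x:=x^0+z+y\ \in\ a+\Lambda .$$
The coordinates of $x^0+z$ lie in $[1/q,1-1/q]$. So the coordinates of $x$ are
integers in $(-1,2)$. Thus $x\in\{0,1\}^I$ and $\gamma(x)=(0,\ell)$, as
required.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{general}}
Write $r=\log|G|/\log n\ge1$. Suppose that integers $B\ge n$ and $q\ge10$
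satisfy
\begin{equation}\label{choice}
B\ge\kappa_0\Big(\frac{\log(5BN|G|)}{\Delta_0}-1\Big)+\frac{10B}q .
\end{equation}
Proposition~\ref{criterion}, with $m=\ell+B$, gives $\sfs_\ell(G)\le\ell+B$
for the multiples $\ell$ of $n$ in $[B,4B]$. The least multiple $\ell_0\ge B$
of $n$ is at most $2B$. Every larger multiple is a sum of multiples of $n$
lying in $[\ell_0,2\ell_0)$. Extracting the corresponding zero-sum
subsequences one after another, we obtain $\sfs_\ell(G)\le\ell+B$ for all
multiples $\ell\ge B$ of $n$. It remains to satisfy (\ref{choice}) with
$B\le B(G)$.

For large $n$, take $q=\lceil\log n\rceil$, and let
$\lambda=\log\log n/\log n$. Then $\kappa_0=n(1+O(\lambda))$, and
(\ref{Delta}) gives $\Delta_0=(1+O(\lambda))\log n$. If $B\le2nr$, then
$$\log(5BN|G|)\le(r+1)\log n+\log(10Nr)\le\big(r+1+O(r\lambda)\big)\log n .$$
Hence the right side of (\ref{choice}) is at most $(1+C_1\lambda)nr$, with an
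absolute constant $C_1>0$. For $n$ at least some absolute $n_0$, we may
therefore take $B=\lceil(1+C_1\lambda)nr\rceil\le2nr$.

For $2\le n<n_0$, take $q=20$. The right side of (\ref{choice}) is then at
most $C_2(r+\log B)+B/2$, with $C_2$ absolute. So $B=\lceil C_3nr\rceil$ works
for a large absolute $C_3$.

In both cases $B\le B(G)$ if the constant $C$ in $\delta_n$ is large enough.
This proves Theorem~\ref{general}. Theorem~\ref{main} follows by taking
$G=C_n^r$ and using (\ref{lower}). \qed

\section{Examples and remarks on sharpness}\label{s-examples}

\subsection{Moduli that are not prime powers}
Gao, Geroldinger, Wang and Zeng \cite{GGWZ} showed that, for every $n$ which
is not a prime power, there are ranks $r$ with $\sfD(C_n^r)>r(n-1)+1$. For
these groups (\ref{lower}) gives $\sfs_{kn}(C_n^r)>(k+r)n-r$ for every $k$. So
the lower bound in Theorem~\ref{main} cannot be an equality in all ranks.
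Conversely, (\ref{lower}) and Theorem~\ref{general} give $\sfD(G)\le B(G)+1$,
which limits the size of this phenomenon. We do not know the best possible
order of $\delta_n$.

\subsection{Short subsequences}
A lower bound on $k$ in terms of $r$ is necessary. For $k=1$, take $n-1$
copies of each vector in $\{0,1\}^r$. Any $n$ terms with sum zero must agree in
each coordinate, which is impossible. Thus $\sfs_n(C_n^r)>2^r(n-1)$.
Exponential lower bounds for each fixed $k$ and large $n$ are proved in
\cite{BGH}. Our argument stops near $k=r$ because the zonotope of Step 2
requires $n$ chosen terms for each dimension of $W_0$.

\subsection{Groups with unequal invariant factors}
Let $G=\bigoplus_{i=1}^rC_{n_i}$ with $n_1\mid\dots\mid n_r=n$. Then
$\sfD(G)>\sum(n_i-1)$, while $B(G)\le(1+\delta_n)rn$. If all but $o(r)$ of the
$n_i$ are equal to $n$, Theorem~\ref{general} and (\ref{lower}) therefore give
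$\sfs_\ell(G)=\ell+(1+o(1))rn$ as $n\to\infty$, for all multiples
$\ell\ge B(G)$ of $n$. When most of the $n_i$ are much smaller than $n$, the
bound still holds, but we do not claim that it is sharp.

\end{document}
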